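\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Complete Classification of Domain Wall Solitons\\ in the Self-Dual Abelian Higgs Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Domain walls of the self-dual Abelian Higgs theory separate a superconducting phase from a magnetic phase and are governed by the Liouville type equation $\Delta u=\e^u-1$. We determine all entire solutions of this equation, in every dimension, with no assumption on symmetry, energy, or behavior at infinity. They are in one-to-one correspondence with the convex regions bounded by quadrics. In particular, every solution is concave, and monotone walls need not be flat, even in the plane. For the planar equation with $N$ prescribed vortices, the solutions correspond to the convex conic regions of area greater than $4\pi N$, with the whole plane giving the solution of Taubes. We also show that every stable solution of the second-order field equations in the plane with a nontrivial Higgs field is self-dual or anti-self-dual, whether or not its energy is finite. The main step is to prove that every entire solution stays within a bounded distance of a global solution of the obstacle problem.
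\end{abstract}

\section{Introduction}

A domain wall is a layer across which a field passes from one phase to another. In a superconductor, the two phases are the Higgs phase, which expels the magnetic field, and the normal or magnetic phase, which the field penetrates. A wall is usually studied by assuming that it is flat, so that the field equations become ordinary differential equations. This leaves open which walls the field equations themselves admit. For the Allen--Cahn equation the question is the subject of De Giorgi's conjecture, and in the plane all monotone walls are flat \cite{GG}. Here we study it for the Abelian Higgs, or Ginzburg--Landau, theory at critical coupling.

At this coupling the theory has a Bogomol'nyi (BPS) structure \cite{B}, and its finite-energy sector is described by two theorems of Taubes \cite{JT,T1,T2}. The first says that solutions of the first-order equations are determined by their vortex points, which may be prescribed freely. The second says that every solution of the second-order equations solves the first-order ones. Domain walls have infinite energy and lie outside both theorems. They arise as the boundaries of vortices of large flux \cite{Bo}. Bolognesi, Chatterjee, Gudnason, and Konishi \cite{Bol} exhibited numerically a single flat wall, pairs of parallel walls, and circular walls, which they called hole-vortices. Cao, Chen, and Yang \cite{CCY} obtained the one-dimensional solutions rigorously by quadrature. As far as we know, no classification has been available without a symmetry ansatz or a condition at infinity. We give one in this paper.

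First, we find all solutions of the vortex-free equation $\Delta u=\e^u-1$ in $\R^n$ (Theorem \ref{th1}). They are labeled by the half-spaces, the ellipsoids, the paraboloids, the cylinders over these, and the whole space. The label describes the region occupied by the Higgs phase. The same list is known from the obstacle problem, where it is due to Sakai \cite{Sakai} in the plane and, after a long history, to Eberle, Figalli, and Weiss \cite{EFW} in general. We use their theorem and do not reprove it. It is natural that the obstacle problem should describe our equation after rescaling. However, a rescaled limit forgets the position and size of an ellipsoid and the opening of a paraboloid, so it cannot classify solutions. Our main point is that, \emph{without rescaling}, each solution differs from a solution of the obstacle problem by a bounded function. Sections 2--4 contain this part of the work.

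Next, in Section 5, we allow finitely many vortices and obtain the first theorem of Taubes with the boundary condition removed (Theorem \ref{th2}). In Section 6, we extend his second theorem to stable solutions of arbitrary energy (Theorem \ref{th3}). Results of the latter kind go back to Bourguignon and Lawson \cite{BL}. For the Abelian Higgs theory, they were proved by Cheng \cite{Cheng} on the sphere and the torus, and by Badran \cite{Badran} in $\R^4$ under quadratic energy growth. We use Cheng's test variations, together with a pointwise bound on the magnetic field that needs no hypothesis at infinity.

Section 7 summarizes the results and their scope.

\section{Domain walls in the Abelian Higgs theory}

In normalized units, the static energy density at critical coupling is
\begin{equation}\label{H}
{\cal H}=|D_1\phi|^2+|D_2\phi|^2+F^2+\frac14(1-|\phi|^2)^2,
\end{equation}
where $\phi$ is a complex scalar field on $\R^2$, $D_j=\pa_j-\ii A_j$, and $F=\pa_1A_2-\pa_2A_1$ is the magnetic field. With the current $J_j=\im(\overline\phi D_j\phi)$, the Euler--Lagrange equations are
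\begin{equation}\label{EL}
D_jD_j\phi=\frac12(|\phi|^2-1)\phi,\qquad \pa_2F=J_1,\qquad \pa_1F=-J_2.
\end{equation}
The identity
\begin{equation}\label{Bog}
{\cal H}=|D_1\phi+\ii D_2\phi|^2+\Big(F-\frac12(1-|\phi|^2)\Big)^2+F+\pa_1J_2-\pa_2J_1
\end{equation}
leads to the self-dual, or BPS, equations
\begin{equation}\label{BPS}
D_1\phi+\ii D_2\phi=0,\qquad F=\frac12(1-|\phi|^2).
\end{equation}
We call $(\phi,A)$ anti-self-dual if $(\overline\phi,-A)$ solves (\ref{BPS}). If $\phi\not\equiv0$ in (\ref{BPS}), then its zeros $p_s$ are isolated. When they are listed with multiplicity, $u=\ln|\phi|^2$ satisfies
\begin{equation}\label{vortex}
\Delta u=\e^u-1+4\pi\sum_s\delta_{p_s},\qquad x\in\R^2.
\end{equation}
Conversely, a solution of (\ref{vortex}) determines a solution of (\ref{BPS}) up to gauge. This reduction \cite{JT} involves no boundary condition. The Higgs phase is $u=0$ and the magnetic phase is $u=-\infty$.

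We begin with the vortex-free equation, which we consider in any dimension $n\geq1$:
\begin{equation}\label{main}
\Delta u=\e^u-1,\qquad u\in C^2(\R^n).
\end{equation}
This is also the Poisson--Boltzmann equation of a one-component plasma in a uniform background.

By a \emph{solid quadric} we mean either $\R^n$ or a set which, after a rigid motion, has the form $K=K_0\times\R^{n-k}$ with $1\leq k\leq n$ and $K_0=\{q_0\leq0\}\subset\R^k$. Here $q_0$ is the member $s=0$ of one of the confocal families
\begin{equation}\label{qs}
q_s(x)=\sum_{i=1}^k\frac{a_ix_i^2}{1+sa_i}-1
\qquad\mbox{or}\qquad
q_s(x)=\sum_{i=1}^{k-1}\frac{a_ix_i^2}{1+sa_i}-2x_k-s,
\end{equation}
with all $a_i>0$. We call $K_0$ the \emph{base} of $K$. It is an ellipsoid in the first case and a paraboloid in the second. For $k=1$ these words mean an interval and a half-line. We associate with $K$ the explicit function
\begin{equation}\label{UK}
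U_K(x)=\frac14\int_0^\infty q_s^+(x)\,\omega(s)\,\dd s,\qquad \omega(s)=\prod_i(1+sa_i)^{-1/2},
\end{equation}
where $q^+=\max\{q,0\}$, and we set $U_{\R^n}=0$. The function $U_K$ vanishes on $K$ and is positive elsewhere. We write $|K|$ for Lebesgue measure.

\begin{theorem}\label{th1}
For every $n\geq1$, the solutions of (\ref{main}) are in one-to-one correspondence with the solid quadrics in $\R^n$, in the following sense.
\begin{enumerate}
\item[(i)] For each solid quadric $K$ there is a solution $u_K$ such that
\begin{equation}\label{bdd}
u_K+U_K\quad\mbox{is bounded on }\R^n.
\end{equation}
For $K=\R^n$ it is $u_K=0$. Otherwise it depends only on the $k$ base variables. If the base is an ellipsoid, $u_K$ is the only solution satisfying (\ref{bdd}) and $\int_{\R^k}\e^{u_K}=|K_0|$. If the base is a paraboloid, $u_K$ is the largest solution lying below $-U_K$.
\item[(ii)] Every solution of (\ref{main}) equals $u_K$ for exactly one $K$.
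\item[(iii)] Every solution is nonpositive and concave, with $-I\leq D^2u\leq0$. If the base of $K$ is a paraboloid, then $\pa_ku_K>0$, and on every line parallel to the $x_k$ axis,
\begin{equation}\label{wall}
u_K\to-\infty\quad\mbox{as }x_k\to-\infty,\qquad u_K\to0\quad\mbox{as }x_k\to\infty.
\end{equation}
\item[(iv)] If $n\leq2$, then (\ref{bdd}) alone determines each of $K$ and $u_K$ from the other.
\end{enumerate}
\end{theorem}

By (\ref{bdd}), $|\phi|^2=\e^u$ lies between two positive multiples of $\e^{-U_K}$. The correspondence commutes with rigid motions, so $u_K$ has exactly the symmetries of $K$. In the plane, the half-planes and strips give the one-dimensional solutions of \cite{CCY}, and the disks give the hole-vortices of \cite{Bol}. Solutions with finite $\int\e^u$ also occur as thermal equilibrium densities of a Coulomb gas in a quadratic potential (cf.\ \cite{AS}). The parabolas give walls that are monotone and connect the two phases on every line of a parallel family, but are not flat. Thus the analogue of De Giorgi's conjecture fails for (\ref{main}) in every dimension $n\geq2$, and the theorem lists all the counterexamples.

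The proof occupies the next two sections.

\section{Analysis of entire solutions by comparison with the obstacle problem}

Set $v=-u$, so that
\begin{equation}\label{v}
\Delta v=1-\e^{-v},\qquad x\in\R^n.
\end{equation}
In Sections 3 and 4, a \emph{solution} is an entire solution of (\ref{v}), and $v_e=e\cdot\nabla v$. We use three known tools.

\medskip\noindent{\bf Comparison.}
The right-hand side of (\ref{v}) is increasing in $v$. Hence the positive and negative parts of the difference of two solutions are subharmonic, and two ordered solutions that agree at a point coincide. Likewise, since $\Delta v_e=\e^{-v}v_e$, the functions $v_e^\pm$ are subharmonic, and if $v_e$ does not change sign it vanishes everywhere or nowhere.

Let $\underline v\leq\overline v$ be a subsolution and a supersolution on $\R^n$, where $\overline v$ may tend to $+\infty$ at finitely many points. The solutions of the Dirichlet problems on the balls $B_R$ with boundary values $\underline v$ lie between $\underline v$ and $\overline v$ and increase with $R$. Their limit is the least entire solution above $\underline v$.

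\medskip\noindent{\bf The Alt--Caffarelli--Friedman formula} (\cite{ACF}; see \cite[Section 2]{EFW} for this form).
Let $n\geq2$, and let $w\in W^{1,2}_{\rm loc}(\R^n)$ be continuous with $w^\pm$ subharmonic. Then
\[
\Phi(w;x,r)=\frac1{r^4}\int_{B_r(x)}\frac{|\nabla w^+|^2}{|y-x|^{n-2}}\,\dd y\int_{B_r(x)}\frac{|\nabla w^-|^2}{|y-x|^{n-2}}\,\dd y
\]
is nondecreasing in $r$ and is at most $Cr^{-4}\sup_{B_{4r}(x)}w^4$. If it tends to zero as $r\to\infty$, then $w$ does not change sign.

\medskip\noindent{\bf The obstacle problem.}
A \emph{global solution} is a function $U\in C^{1,1}_{\rm loc}(\R^n)$ with
\begin{equation}\label{obs}
U\geq0,\qquad \Delta U=\one_{\{U>0\}}.
\end{equation}
Global solutions are closed under locally uniform limits, and the difference of two of them has subharmonic positive and negative parts. As $r\to\infty$, $r^{-2}U(rx)$ converges locally uniformly to $0$, to $\frac12((x\cdot\nu)^+)^2$ with $|\nu|=1$, or to $\frac12x\cdot Qx$ with $Q$ symmetric, $Q\geq0$, and $\tr Q=1$ \cite{Caf,PSU}. The classification theorem (\cite{Sakai} for $n=2$, \cite[Theorem 1.1]{EFW} for all $n\geq2$, and elementary for $n=1$) states that
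\begin{equation}\label{class}
\mbox{\em either $U$ is a quadratic polynomial or $\{U=0\}$ is a solid quadric.}
\end{equation}

From the monotonicity formula, with a dummy variable added if $n=1$, we obtain an ordering principle:
\begin{equation}\label{order}
\begin{array}{c}
\mbox{\em two solutions of (\ref{v}), or two global solutions of (\ref{obs}),}\\
\mbox{\em whose difference is ${\rm o}(|x|)$ at infinity are ordered.}
\end{array}
\end{equation}

We first show that all solutions are convex.

\begin{lemma}\label{convex}
Every solution satisfies $v\geq0$, $|\nabla v|\leq C\sqrt v$, and $0\leq D^2v\leq I$. If $v_{ee}$ vanishes at one point, then $v_e\equiv0$.
\end{lemma}

\begin{proof}
We recall the Keller--Osserman argument \cite{Keller,Oss}. If $z\in C^2(\R^n)$ satisfies $\Delta z\geq z^2/2$ on $\{z>0\}$, then $z\leq CR^2(R^2-|x|^2)^{-2}$ in each $B_R$, and so $z\leq0$. Taking $z=-v$ gives $v\geq0$, hence $0\leq\Delta v\leq1$.

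The Harnack inequality and the interior gradient estimate give
\[
\sup_{B_r(x)}v\leq C(v(x)+r^2),\qquad |\nabla v(x)|\leq C\Big(\frac{v(x)}r+r\Big),\qquad r>0.
\]
Optimizing in $r$ yields $|\nabla v|\leq C\sqrt v$. Thus there is $c>0$ such that $v\geq v(x)/4$ on the ball of radius $c\sqrt{v(x)}$ about $x$. Let $r=\max\{1,c\sqrt{v(x)}\}$. On $B_r(x)$ we have $v\leq Cr^2$ and
\[
r|\nabla\Delta v|=r\e^{-v}|\nabla v|\leq Cr^2\e^{-v}\leq C.
\]
The Schauder estimate on this ball gives $|D^2v(x)|\leq C$, with $C$ independent of $x$.

Differentiating (\ref{v}) twice, we find
\begin{equation}\label{vee}
\Delta v_{ee}-\e^{-v}v_{ee}=-\e^{-v}v_e^2\leq0.
\end{equation}
Hence $z=(-v_{ee})^+$ is bounded and subharmonic. Suppose that $m=\sup z>0$. The function $m-z$ is nonnegative and superharmonic. For any $x$ and any $R>|x|$, its average over $B_R$ is at most $2^n$ times its average over $B_{2R}(x)$, and therefore at most $2^n(m-z(x))$. So these averages tend to zero as $R\to\infty$. Since $v_{ee}$ is bounded, it follows that $v_{ee}(R\,\cdot)\to-m$ in $L^1_{\rm loc}$. A subsequential limit $U$ of $R^{-2}v(R\,\cdot)$ then satisfies $U\geq0$ and $U_{ee}=-m$ on $\R^n$, which is impossible.

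Thus $D^2v\geq0$, and $D^2v\leq I$ because $\Delta v\leq1$. If $v_{ee}$ vanishes at a point, it vanishes identically by (\ref{vee}) and the strong maximum principle. Then $v$ is affine and nonnegative on every line parallel to $e$, so $v_e\equiv0$.
\end{proof}

In particular, a solution is constant along any line on which it is bounded, and the only bounded solution is zero.

Next we attach a matrix to each solution. The idea of applying the monotonicity formula to directional derivatives, and comparing the resulting matrices, comes from the regularity theory of the obstacle problem \cite{Caf,CKS}.

\begin{lemma}\label{matrix}
Let $n\geq2$. For each solution $v$ there is a symmetric matrix $Q\geq0$ with $\tr Q\in\{0,1\}$ such that
\begin{equation}\label{PhiQ}
\lim_{r\to\infty}\Phi(v_e;x,r)=c_n|Qe|^4\qquad\mbox{for all }x,e\in\R^n,
\end{equation}
where $c_n>0$ depends only on $n$. Suppose in addition that $v$ is invariant along a proper subspace $Z$ and that $v\geq c\dist(x,Z)-C$ for some $c>0$. Then $\tr Q=1$ and $Z\subset\ker Q$.
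\end{lemma}

\begin{proof}
Put $v^r(x)=r^{-2}v(rx)$. By Lemma \ref{convex}, $v^r$ converges in $C^1_{\rm loc}$ along some sequence $r\to\infty$ to a function $U\geq0$ of class $C^{1,1}$. On $\{U>0\}$ we have $\Delta v^r=1-\exp(-r^2v^r)\to1$. On $\{U=0\}$ we have $\Delta U=0$ almost everywhere. There the bounded nonnegative functions $\Delta v^r$ tend to zero weakly, hence in $L^1_{\rm loc}$. So $U$ is a global solution, and $v^r\to U$ in $W^{2,p}_{\rm loc}$ for every $1<p<\infty$.

The set of such limits $U$ is closed and invariant under rescaling. We may therefore choose the sequence so that $U$ is $0$, $\frac12((x\cdot\nu)^+)^2$, or $\frac12x\cdot Qx$ with $\tr Q=1$. In the first two cases $U_e$ does not change sign, and we set $Q=0$. In every case, the strong convergence and the Hessian bound give, along the sequence,
\[
\Phi(v_e;x,r)=\Phi((v^r)_e;x/r,1)\to\Phi(U_e;0,1)=c_n|Qe|^4.
\]
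Monotonicity in $r$ gives (\ref{PhiQ}). Under the additional hypothesis, $\Delta v^r\to1$ almost everywhere. So $U$ is of the third kind, and it is invariant along $Z$.
\end{proof}

The next lemma is the key estimate. It says that a wall cannot become arbitrarily flat in profile as one moves along it to infinity. It is false for general convex functions.

\begin{lemma}\label{slope}
If $v\not\equiv0$ is a solution and $a>\inf v$, then $\inf\{|\nabla v(x)|:v(x)=a\}>0$.
\end{lemma}

\begin{proof}
After discarding the variables on which $v$ does not depend, we may assume that $v_e\not\equiv0$ for every $e\neq0$. If $n=1$, the level set has at most two points and neither is critical. So let $n\geq2$, and suppose that $v(x_j)=a$ and $\nabla v(x_j)\to0$.

Along a subsequence, $v(x_j+\cdot)$ converges in $C^2_{\rm loc}$ to a solution $\tilde v$ that attains its minimum $a>0$ at the origin. Let $Z=\ker D^2\tilde v(0)$. This is a proper subspace because $\Delta\tilde v(0)>0$. By Lemma \ref{convex}, $\tilde v$ is invariant along $Z$. Its restriction to $Z^\perp$ is convex with a nondegenerate minimum at $0$, so $\tilde v\geq c\dist(x,Z)-C$. If $Q$ and $\tilde Q$ are the matrices of $v$ and $\tilde v$, we thus have $\tr\tilde Q=1$ and $Z\subset\ker\tilde Q$.

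For every $r$ and $e$, monotonicity gives
\[
\Phi(\tilde v_e;0,r)=\lim_{j\to\infty}\Phi(v_e;x_j,r)\leq c_n|Qe|^4.
\]
Hence $|\tilde Qe|\leq|Qe|$. For an orthonormal basis $\{e_i\}$ of eigenvectors of $Q$, we get
\[
1=\sum_ie_i\cdot\tilde Qe_i\leq\sum_i|\tilde Qe_i|\leq\sum_i|Qe_i|=\tr Q\leq1.
\]
Equality holds throughout, so $\tilde Q=Q$. If $0\neq e\in Z$, then $Qe=0$, and (\ref{PhiQ}) shows that $v_e$ does not change sign. Therefore $v_e(0)\neq0$. The linear functional $e\mapsto v_e(0)$ is thus injective on $Z$, and
\[
\dim Z\leq1.
\]

Now define $\mu(z)=\inf_{y\in Z^\perp}v(y+z)$ for $z\in Z$. This is a finite convex function with $\inf\mu=\inf v<a$. Let $z_j$ be the projection of $x_j$ onto $Z$, and fix $z\in Z$. The convex functions $y\mapsto v(x_j+y+z)$ on $Z^\perp$ converge locally uniformly to $\tilde v(y)$, which has a strict minimum at $0$. For large $j$ they therefore attain their minima in the unit ball, and
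\begin{equation}\label{mu}
\mu(z_j+z)\to a\qquad\mbox{for every }z\in Z.
\end{equation}
If $\{z_j\}$ has a bounded subsequence, (\ref{mu}) gives $\mu\equiv a$. Otherwise $Z$ is a line, and we may assume $z_j\to+\infty$ on it. A convex function that is bounded along such a sequence is nonincreasing, so $\inf\mu=a$. Both conclusions contradict $\inf\mu<a$.
\end{proof}

We can now make the comparison with the obstacle problem.

\begin{lemma}\label{sandwich}
For every solution $v$ there are a global solution $U$ of (\ref{obs}) and a constant $M$ such that $v-M\leq U\leq v$ on $\R^n$.
\end{lemma}

\begin{proof}
We may assume $v>0$. Take $a>\inf v$, let $c>0$ be the infimum in Lemma \ref{slope}, and let $d$ be the distance to the smooth convex set $\{v\leq a\}$. If $d(x)>0$ and $z$ is the nearest point of that set, then $x-z$ is a positive multiple of $\nabla v(z)$. Convexity gives
\[
v(x)\geq a+c\,d(x).
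\]
Where $d>0$, we also have $|\nabla d|=1$ and $\Delta d\leq(n-1)/d$. Put $d_0=2n/c$ and
\[
W=v+\frac2{c^2}\e^{-cd}-M.
\]
On $\{d>d_0\}$,
\[
\Delta W=1-\e^{-v}+2\e^{-cd}\Big(1-\frac{\Delta d}c\Big)\geq1-\e^{-v}+\e^{-cd}\geq1.
\]
Since $\sqrt v$ is Lipschitz, $v$ is bounded on $\{d\leq d_0\}$. Choose $M$ so large that $W<0$ on this set and $W\leq v$ everywhere.

Let $U^R$ solve the obstacle problem (\ref{obs}) in $B_R$ with boundary values $v$. On $\{U^R>v\}$ we have $\Delta U^R=1\geq\Delta v$. On $\{W>U^R\}$ we have $W>0$, so $\Delta W\geq1\geq\Delta U^R$. By the maximum principle both sets are empty, and
\[
v-M\leq W\leq U^R\leq v\qquad\mbox{in }B_R.
\]
Since $0\leq\Delta U^R\leq1$, a subsequence converges locally uniformly as $R\to\infty$. Its limit is the required $U$.
\end{proof}

\section{Construction and uniqueness of the domain walls}

In this section we prove Theorem \ref{th1}, writing $v_K=-u_K$. If $v-U_K$ is bounded, then $v$ depends only on the base variables of $K$, by Lemma \ref{convex}. So in Lemmas \ref{UKlem}--\ref{ell} we take $K=K_0\subset\R^k$. Let $\Gamma$ be the standard fundamental solution in $\R^k$, with $\Delta\Gamma=\delta$.

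We first collect the properties of $U_K$. They are classical facts of potential theory, and we include the short proofs.

\begin{lemma}\label{UKlem}
\begin{enumerate}
\item[(i)] $U_K$ is the only global solution with zero set $K$. It satisfies $0\leq D^2U_K\leq I$ and $U_K\geq c(\dist(x,K)-1)$ for some $c>0$.
\item[(ii)] If $K$ is a paraboloid and $k\geq2$, then $|\pa_kU_K|\leq C|x|^{1/2}$.
\item[(iii)] If $K$ is an ellipsoid as in (\ref{qs}), then
\begin{equation}\label{pot}
U_K=\frac12x\cdot Qx-\Gamma*\one_K+\mbox{\rm constant},
\end{equation}
where $Q$ is a positive definite diagonal matrix of trace one. Every such $Q$ occurs, and $|K|$ may be prescribed at the same time.
\end{enumerate}
\end{lemma}

\begin{proof}
From (\ref{qs}) we have $\pa_sq_s=-\frac14|\nabla q_s|^2$ and $\omega\Delta q_s=-4\omega'$. For $x\notin K$, let $\sigma(x)>0$ be the unique root of $q_\sigma(x)=0$. Then $\nabla\sigma=4\nabla q_\sigma/|\nabla q_\sigma|^2$, and
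\begin{equation}\label{grad}
\nabla U_K=\frac14\int_0^\sigma\omega\nabla q_s\,\dd s,\qquad \Delta U_K=(1-\omega(\sigma))+\omega(\sigma)=1.
\end{equation}
Since $\sigma\to0$ at $\pa K$, the function $U_K$ is $C^1$. It is convex because each $q_s^+$ is. Hence it is a global solution with $0\leq D^2U_K\leq I$. Two global solutions with zero set $K$ differ by a harmonic function that vanishes on $K$, so they coincide.

Let $d=\dist(x,K)>0$, let $z\in\pa K$ be the nearest point, and put $g=|\nabla q_0(z)|$. The number $g$ has a positive lower bound $g_0$ on $\pa K$. Using $q_0(\xi)\geq\nabla q_0(z)\cdot(\xi-z)$, we get
\[
q_s(x)=\min_\xi\Big\{q_0(\xi)+\frac{|x-\xi|^2}s\Big\}\geq gd-\frac{sg^2}4.
\]
Integration over $0<s<4d/g$ gives $U_K\geq\frac12d^2\omega(4d/g_0)$. So $U_K\geq c>0$ where $d=1$, and convexity completes the proof of (i).

For a paraboloid, write $x=(x',x_k)$. Since $q_s\leq|x'|^2/s+2|x_k|-s$, we have $\sigma\leq|x'|+2|x_k|$. If $k\geq2$, then $\omega(s)\leq Cs^{-1/2}$, and (ii) follows from (\ref{grad}).

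For an ellipsoid, $U_K+\Gamma*\one_K$ is even, grows at most quadratically, and has Laplacian one. So it is an even quadratic polynomial. Letting $|x|\to\infty$ in (\ref{grad}) gives (\ref{pot}) with diagonal entries
\[
Q_i=\frac12\int_0^\infty\frac{a_i\,\omega(s)}{1+sa_i}\,\dd s,\qquad \sum_iQ_i=1.
\]
These formulas define a map of the closed simplex $\{a_i\geq0,\ \sum a_i=1\}$ into itself. Each $Q_i$ is lower semicontinuous by Fatou's lemma, and their sum is constant, so the map is continuous. Also $Q_i=0$ if and only if $a_i=0$. The map therefore preserves every face, has degree one, and takes the open simplex onto itself. Finally, multiplying all $a_i$ by the same positive number changes $|K|$ and leaves $Q$ fixed.
\end{proof}

\begin{lemma}\label{least}
There is a least solution $v$ above $U_K$, and $v-U_K$ is bounded.
\end{lemma}

\begin{proof}
The function $U_K$ is a subsolution of (\ref{v}). To find a supersolution, let $\eta$ be the multiple of $(1+|x|^2)^{-(k+3)/2}$ with integral one. It is even and has a finite second moment, so Lemma \ref{UKlem}(i) gives
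\[
U_K\leq\eta*U_K\leq U_K+C_1.
\]
The curvatures of $\pa K$ are bounded, so $|K\cap B_1(z)|$ has a positive lower bound for $z\in K$. Together with the lower bound on $U_K$, this gives, for $C_2$ large,
\[
\eta*\one_K\geq c\,(1+\dist(x,K))^{-k-3}\geq\e^{-U_K-C_2}.
\]
Thus $\overline v=\eta*U_K+C_2$ satisfies $\Delta\overline v=1-\eta*\one_K\leq1-\e^{-\overline v}$, and the lemma follows by comparison.
\end{proof}

For a paraboloid $K$, we define $v_K$ to be this least solution. Let $e_k$ be the unit vector along the $x_k$ axis.

\begin{lemma}\label{par}
Let $K$ be a paraboloid. Then $u_K=-v_K$ satisfies $\pa_ku_K>0$ and (\ref{wall}). Every solution $v$ for which $v-U_K$ is bounded equals $v_{K-se_k}$ for some $s\in\R$.
\end{lemma}

\begin{proof}
Fix $x'$. As $x_k\to-\infty$, we have $v_K\geq U_K\to\infty$. As $x_k\to\infty$, the set $K$ contains larger and larger balls about $(x',x_k)$, and $v_K$ is bounded on $K$. Every limit of the corresponding translates of $v_K$ is a bounded solution, hence zero. This proves (\ref{wall}). Convexity and the strong maximum principle now give $\pa_kv_K<0$.

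Let $v-U_K$ be bounded. If $k=1$, then $|v-v_K|$ is bounded and convex, hence constant, and (\ref{v}) forces $v=v_K$. If $k\geq2$, use (\ref{wall}) and $v(0)>0$ to choose $s$ with $v_K(se_k)=v(0)$. By Lemma \ref{UKlem}(ii),
\[
v(x)-v_K(x+se_k)={\rm O}(1+|x|^{1/2}).
\]
These two solutions are ordered by (\ref{order}) and agree at the origin. So $v=v_K(\cdot+se_k)=v_{K-se_k}$.
\end{proof}

\begin{lemma}\label{ell}
Let $K$ be an ellipsoid. There is exactly one solution $v_K$ such that $v_K-U_K$ is bounded and $\int\e^{-v_K}=|K|$. Every solution in $\R^k$ that satisfies $v\geq c|x|^2-C$ for some $c>0$ is of this form.
\end{lemma}

\begin{proof}
Two solutions at a bounded distance from $U_K$ are ordered by (\ref{order}), so they coincide if their integrals agree. This proves uniqueness.

For $k\leq2$, take the solution $v$ of Lemma \ref{least}. The bounded function $v-U_K$ has the integrable Laplacian $\one_K-\e^{-v}$. If the integral of this Laplacian were not zero, the spherical means of $v-U_K$ would be unbounded. Hence $\int\e^{-v}=|K|$.

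For $k\geq3$, let $p=\frac12x\cdot Qx$ be as in (\ref{pot}), so that $U_K-p$ is bounded. For $t\in\R$, the function $p+t$ is a subsolution. Since $\Gamma<0$, the function $p+t-\Gamma*\e^{-p-t}$ is a supersolution above it. We obtain a solution $v^t$ with $v^t-p\to t$ at infinity, and Liouville's theorem gives
\[
v^t=p+t-\Gamma*\e^{-v^t}.
\]
The maximum principle gives $0\leq v^{t'}-v^t\leq t'-t$ for $t<t'$, so $m(t)=\int\e^{-v^t}$ is continuous. We have $m(t)\leq\e^{-t}\int\e^{-p}\to0$ as $t\to\infty$. Since $\e^{-v^t}\leq1$, we also have $0\leq v^t(0)\leq t+C(1+m(t))$, so $m(t)\to\infty$ as $t\to-\infty$. Thus $m(t)=|K|$ for some $t$.

Finally, let $v\geq c|x|^2-C$. The function $v+\Gamma*\e^{-v}$ has Laplacian one and quadratic growth, and $\Gamma*\e^{-v}={\rm O}(1+|x|)$. After a rigid motion, it therefore equals $\frac12x\cdot Qx$ plus a constant, where $Q$ is positive definite and diagonal with trace one. Choose an ellipsoid $K$ with this $Q$ and with $|K|=\int\e^{-v}$. By (\ref{pot}),
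\[
v-U_K=\Gamma*(\one_K-\e^{-v})+\mbox{constant}.
\]
The density on the right is bounded, decays like a Gaussian, and has integral zero. Its potential is thus bounded in every dimension, and $v=v_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Parts (i) and (iii) follow from Lemmas \ref{convex} and \ref{least}--\ref{ell}.

For (ii), let $v$ be a solution and let $U$ be given by Lemma \ref{sandwich}. If $U=0$, then $v$ is bounded, so $v=0$. Otherwise, discard the directions along which $U$ is constant; $v$ is also constant along them. By (\ref{class}) and Lemma \ref{UKlem}(i), there are three cases. The function $U$ is a quadratic polynomial with positive definite Hessian, or $U=U_K$ for an ellipsoid $K$, or $U=U_K$ for a paraboloid $K$. Lemma \ref{ell} applies in the first two cases and Lemma \ref{par} in the third. So $v$ is one of the solutions we have constructed.

Suppose now that $v_K=v_{K'}$, so that $U_K-U_{K'}$ is bounded. These two convex functions are constant along the same directions, and we may pass to the bases in a common $\R^k$. By (\ref{order}), one of $K,K'$ contains the other. Since $U_K$ tends to infinity at infinity exactly when $K$ is bounded, the bases are both ellipsoids or both paraboloids. Nested ellipsoids of the same volume $\int\e^{-v_K}$ are equal. For half-lines, the boundedness of $U_K-U_{K'}$ gives $K=K'$ at once.

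For paraboloids with $k\geq2$, Lemma \ref{UKlem}(ii) and (\ref{order}) show that $U_K(\cdot+se_k)$ and $U_{K'}$ are ordered for every $s$. The two sets of $s$ corresponding to the two orders are closed and cover $\R$. Both are nonempty, as we see by evaluating at a point outside $K'$ and letting $s\to\pm\infty$. Hence they intersect, and $K'=K-se_k$ for some $s$. Then $v_K=v_K(\cdot+se_k)$, and strict monotonicity gives $s=0$.

For (iv), the absolute value of a bounded difference of two solutions is bounded and subharmonic. If $n\leq2$ it is constant, and (\ref{v}) forces it to vanish. So (\ref{bdd}) determines $u_K$. If $u_K+U_{K'}$ is also bounded, then $u_K=u_{K'}$, and $K=K'$ by (ii).
\end{proof}

\section{Vortices in the presence of domain walls}

We return to the plane and to (\ref{vortex}) with $N$ points $p_1,\dots,p_N$, not necessarily distinct. A solution is a function $u$ satisfying the equation for which $u-\sum_s\ln|x-p_s|^2$ is smooth. No condition is imposed at infinity.

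\begin{theorem}\label{th2}
For any $p_1,\dots,p_N\in\R^2$, the solutions of (\ref{vortex}) are in one-to-one correspondence with the following sets $K$: the whole plane, the half-planes, the strips, the convex regions bounded by parabolas, and the solid ellipses with
\begin{equation}\label{area}
|K|>4\pi N.
\end{equation}
The solution corresponding to $K$ is the only one for which $u+U_K$ is bounded near infinity. It satisfies $u\leq u_K$ and
\begin{equation}\label{flux}
\int_{\R^2}(\e^{u_K}-\e^u)=4\pi N.
\end{equation}
\end{theorem}

The case $K=\R^2$ is the solution of Taubes. Identity (\ref{flux}) says that the vortices add the flux $2\pi N$ to that of the wall. Condition (\ref{area}) has the form of the area bound for vortices on a closed surface \cite{Br,WY}, although here the area is selected by the solution. This agrees with Baptista's observation \cite{Bap} that adding vortices to a solution amounts to solving the vortex equation in the metric $|\phi|^2|\dd x|^2$.

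\begin{proof}
We may assume $N\geq1$. For a smooth compactly supported $\chi\geq0$ with $\int\chi=4\pi N$, set
\[
G=\sum_{s=1}^N\ln|x-p_s|^2-\Gamma*\chi,\qquad\mbox{so that}\qquad \Delta G=4\pi\sum_{s=1}^N\delta_{p_s}-\chi.
\]
The function $G$ is bounded above and tends to zero at infinity.

We first remove the vortices from a given solution $u$. Fix any such $\chi$. The function $\overline u=u-G+C$ is smooth, and for $C$ large we have $\e^{\overline u}\geq2\e^u$ and $\e^{\overline u}\geq2\chi$. Then
\[
\Delta\overline u=\e^u-1+\chi\leq\e^{\overline u}-1.
\]
So $-\overline u$ is a subsolution of (\ref{v}), and $-u$ is a supersolution above it with poles at the $p_s$. There is therefore a solution of (\ref{main}) between $u$ and $\overline u$. By Theorem \ref{th1} it is some $u_K$. Hence $u\leq u_K$, and $u+U_K$ is bounded near infinity.

Let $m(r)$ be the mean of $u_K-u$ over the circle $|x|=r$. For large $r$,
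\[
2\pi r\,m'(r)=\int_{B_r}(\e^{u_K}-\e^u)-4\pi N.
\]
The right-hand side is monotone in $r$ and $m$ is bounded, so the limit of the right-hand side is zero. This is (\ref{flux}). Now $\int\e^{u_K}=|K|$ for every $K$, both sides being infinite when $K$ is unbounded. Thus (\ref{flux}) implies $|K|>4\pi N$. By Theorem \ref{th1}(iv), $u$ determines $K$.

Conversely, let $|K|>4\pi N$ and put $\rho=\e^{u_K}$. Since $\int\rho>4\pi N$, we can choose $\chi$ as above with $\chi\leq\theta\rho$ for some $\theta<1$. Choose $C$ with $\e^{G-C}\leq1-\theta$, and set $\underline u=u_K+G-C$. Then $u=\underline u+g$ solves (\ref{vortex}) if and only if
\begin{equation}\label{g}
\Delta g=\e^{\underline u}\e^g-\rho+\chi,
\end{equation}
where the coefficient $\e^{\underline u}$ is smooth and nonnegative. Zero is a subsolution of (\ref{g}), because $\e^{\underline u}\leq(1-\theta)\rho\leq\rho-\chi$. The positive function $C-G$ solves (\ref{g}) away from the $p_s$ and tends to $+\infty$ at these points. Hence the solution $g^R$ of (\ref{g}) in $B_R$ with zero boundary values satisfies $0\leq g^R\leq C-G$. The functions $g^R$ are locally bounded in $L^1$ and have uniformly bounded Laplacians. A subsequence converges to an entire solution $g$, and $u=\underline u+g$ has the required behavior.

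Finally, if $u_1$ and $u_2$ correspond to the same $K$, then $u_1-u_2$ is smooth and bounded, and $|u_1-u_2|$ is subharmonic. So $u_1-u_2$ is constant, and the equation shows that it is zero.
\end{proof}

\section{Self-duality of stable solutions}

We now consider smooth solutions of the second-order equations (\ref{EL}). Such a solution is \emph{stable} if the second variation of $\int{\cal H}$ is nonnegative for all smooth compactly supported variations of $(\phi,A)$. Once finite energy is dropped, (\ref{EL}) no longer implies self-duality, as the example $\phi=\tanh(x_1/2)$, $A=0$ shows. Stability restores the implication.

\begin{theorem}\label{th3}
For a solution of (\ref{EL}) on $\R^2$ with $\phi\not\equiv0$, the following are equivalent.
\begin{enumerate}
\item[(i)] It is stable.
\item[(ii)] It is self-dual or anti-self-dual.
\item[(iii)] It minimizes the energy with respect to compactly supported perturbations.
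\end{enumerate}
Consequently, up to gauge and the conjugation $(\phi,A)\mapsto(\overline\phi,-A)$, the stable solutions for which $\phi$ has finitely many zeros are exactly those of Theorem \ref{th2}.
\end{theorem}

Identity (\ref{Bog}) gives (ii)$\Rightarrow$(iii), and (iii)$\Rightarrow$(i) is clear. To prove (i)$\Rightarrow$(ii), put $\pa_\pm=\pa_1\pm\ii\pa_2$, $D_\pm=D_1\pm\ii D_2$, and
\[
w=\frac12(1-|\phi|^2),\qquad \psi=D_+\phi,\qquad P=w-F,\qquad \tilde P=w+F.
\]
Conjugation interchanges $P$ and $\tilde P$. We have $D_\mp D_\pm=D_jD_j\pm F$ and $\overline\phi D_j\phi=-\pa_jw+\ii J_j$. Hence (\ref{EL}) becomes
\begin{equation}\label{first}
D_-\psi=-P\phi,\qquad \pa_+P=-\overline\phi\psi.
\end{equation}
Applying $D_+$ to the first equation and $\pa_-$ to the second gives
\begin{equation}\label{second}
D_jD_j\psi=(|\phi|^2-w+2F)\psi,\qquad -\Delta P+|\phi|^2P=|\psi|^2.
\end{equation}

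The following bound is known for finite-energy solutions \cite{JT}. We need it for all solutions.

\begin{lemma}\label{field}
Every solution of (\ref{EL}) on $\R^2$ with $\phi\not\equiv0$ satisfies $|F|\leq\frac12(1-|\phi|^2)$. Moreover, $\int_{B_R}|\psi|^2\leq CR^2$ for $R\geq1$.
\end{lemma}

\begin{proof}
We have $\Delta|\phi|^2\geq|\phi|^2(|\phi|^2-1)$. The Keller--Osserman argument applied to $z=|\phi|^2-1$ gives $|\phi|\leq1$. By (\ref{first}), $|\nabla P|=|\phi||\psi|\leq|\psi|$. So (\ref{second}) yields
\[
\Delta\e^P=\e^P(\Delta P+|\nabla P|^2)\leq\e^P|\phi|^2P.
\]
Thus $\min\{\e^P,1\}$ is a positive superharmonic function on $\R^2$, and it must be constant. Either $P\geq0$ everywhere or $P$ is a negative constant. In the second case (\ref{second}) forces $\phi\equiv0$. So $P\geq0$, and $\tilde P\geq0$ by conjugation. This is the first assertion.

Since $P+\tilde P=2w\leq1$, we have $0\leq P\leq1$. The second assertion follows by integrating the equation for $P$ against a cutoff function.
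\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Consider a compactly supported variation $(\phi+t\eta,A+t\alpha)$. After an integration by parts, the coefficient of $t^2$ in the energy is
\begin{align*}
\int\Big(&|D\eta|^2-w|\eta|^2+(\re\overline\phi\eta)^2+|\phi|^2|\alpha|^2+(\pa_1\alpha_2-\pa_2\alpha_1)^2\\
&+2(\pa_j\alpha_j)\im(\overline\phi\eta)+4\alpha_j\im(\overline{D_j\phi}\,\eta)\Big).
\end{align*}
Adding $\int(\pa_j\alpha_j-\im\overline\phi\eta)^2$, we see that stability implies
\[
{\cal Q}(\eta,\alpha)=\int\Big(|D\eta|^2+(|\phi|^2-w)|\eta|^2+|\nabla\alpha|^2+|\phi|^2|\alpha|^2+4\alpha_j\im(\overline{D_j\phi}\,\eta)\Big)\geq0.
\]

Let $\zeta$ be a real cutoff function. Following \cite{BL,Cheng}, we use the two variations
\[
\eta=\zeta\psi,\quad\alpha=(0,-\zeta P),\qquad\mbox{and}\qquad\eta=\ii\zeta\psi,\quad\alpha=(-\zeta P,0).
\]
For each of them, (\ref{second}) gives
\begin{align*}
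\int\big(|D\eta|^2+(|\phi|^2-w)|\eta|^2\big)&=\int\big(|\nabla\zeta|^2-2F\zeta^2\big)|\psi|^2,\\
\int\big(|\nabla\alpha|^2+|\phi|^2|\alpha|^2\big)&=\int\big(|\nabla\zeta|^2P^2+\zeta^2P|\psi|^2\big).
\end{align*}
Since $\im(\overline{D_2\phi}\,\psi)+\re(\overline{D_1\phi}\,\psi)=|\psi|^2$, the two coupling terms add up to $-4\int\zeta^2P|\psi|^2$. Adding the two inequalities ${\cal Q}\geq0$ and using $2F+P=\tilde P$, we obtain
\begin{equation}\label{stab}
\int\zeta^2\tilde P|\psi|^2\leq\int|\nabla\zeta|^2(|\psi|^2+P^2).
\end{equation}
By approximation, this holds for compactly supported Lipschitz $\zeta$. Take $\zeta=1$ on $B_R$, $\zeta=2-\ln|x|/\ln R$ for $R<|x|<R^2$, and $\zeta=0$ elsewhere. Summing over dyadic annuli and using Lemma \ref{field}, we find that the right-hand side of (\ref{stab}) is ${\rm O}(1/\ln R)$. Since $\tilde P\geq0$, we conclude that $\tilde P|\psi|^2\equiv0$.

The conjugate of (\ref{second}) reads $-\Delta\tilde P+|\phi|^2\tilde P=|D_-\phi|^2$. So either $\tilde P\equiv0$ or $\tilde P>0$ everywhere. In the first case $D_-\phi\equiv0$, and the solution is anti-self-dual. In the second case $\psi\equiv0$. Then (\ref{first}) shows that $P$ is constant and $P\phi\equiv0$, so $P\equiv0$ and the solution is self-dual.
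\end{proof}

\section{Conclusions}

We have classified the domain walls of the self-dual Abelian Higgs theory with no ansatz and no condition at infinity. The results are as follows.

\begin{enumerate}
\item[(i)] The entire solutions of $\Delta u=\e^u-1$ in $\R^n$ correspond one-to-one to the solid quadrics. Each solution is concave and is given, up to a bounded error, by the explicit function $-U_K$. In the plane, besides the vacuum, there are a two-parameter family of flat walls, a three-parameter family of strips, a four-parameter family of parabolic walls, and a five-parameter family of elliptic droplets. There are no other solutions.

\item[(ii)] Any $N$ vortices may be placed at arbitrary points in any of these planar backgrounds, in exactly one way, provided that the region $K$ has area greater than $4\pi N$. This produces all solutions of the vortex equations with finitely many zeros.

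\item[(iii)] In the plane, stability, local minimality, and self-duality up to conjugation are equivalent for solutions of the second-order equations with $\phi\not\equiv0$. Hence the list in (ii) contains, up to conjugation, every stable static configuration whose Higgs field has finitely many zeros. In particular, the curved walls are local energy minimizers.
\end{enumerate}

Theorem \ref{th3} places no restriction on the number of zeros, but we have not classified the self-dual solutions with infinitely many vortices. Noncritical couplings and the non-Abelian walls of \cite{Bol,CCY} are also outside the scope of our results.

\end{document}
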